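\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\EE}{E}
\DeclareMathOperator{\PP}{P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Majority Is Stablest for Every Interchange Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Majority Is Stablest theorem bounds the noise correlation of functions on a product space by that of Gaussian half-spaces. It has been extended to slices and multi-slices with a bounded alphabet, for noise that treats all coordinates alike.

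We prove it on the symmetric group, for the interchange process on an arbitrary weighted graph. If $f:S_n\to[0,1]$ is resilient and $g:S_n\to[0,1]$ is arbitrary, then their correlation at time $t$ is at most Borell's bound with parameter $e^{-\lambda t}$, plus a small error. Here $\lambda$ is the spectral gap of a single particle, and the error is uniform in $n$, $t$ and the graph. The bound is tight whenever the gap has a delocalized eigenvector. The main step is a criterion for general random walks on $S_n$: one operator norm estimate, on the representations of high level, implies the Gaussian bound.
\end{abstract}

\section{Introduction}

The Majority Is Stablest theorem \cite{MOO} transfers Borell's Gaussian inequality \cite{Borell} to the discrete cube. It underlies sharp results in hardness of approximation \cite{KKMO} and in social choice. Versions are known on the slice \cite{FKMW,FM} and on multi-slices with a bounded alphabet \cite{BKLM}. On the symmetric group, hypercontractivity gives small-set expansion for global sets \cite{FKLM}. To our knowledge, however, the sharp Gaussian bound has remained open there, even for random transpositions. We prove it for random transpositions and for every other interchange process.

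Let $Z_1,Z_2$ be standard Gaussians with correlation $\rho$, let $\Phi$ be their distribution function, and put
\[
\Gamma_\rho(a,b)=\PP\big[Z_1\le\Phi^{-1}(a),\ Z_2\le\Phi^{-1}(b)\big].
\]
We write $\mu_f=\EE[f]$. The form of the theorem that we extend is due to Mossel.

\begin{theorem}[\cite{Mossel}, informal statement]
Suppose that fixing boundedly many coordinates barely changes the mean of $f:\{-1,1\}^n\to[0,1]$. Then for every $g:\{-1,1\}^n\to[0,1]$ and $\rho$-correlated inputs $x,y$, where $0\le\rho<1$, we have $\EE[f(x)g(y)]\le\Gamma_\rho(\mu_f,\mu_g)+\eps$.
\end{theorem}

The hypothesis makes sense for permutations. We give $S_n$ the uniform measure and think of $\sigma(x)$ as the label at site $x$.

\begin{definition}
A function $f:S_n\to\mathbb R$ is \emph{$(r,\alpha)$-resilient} if
\[
\big|\EE[f\mid \sigma|_S=z]-\mu_f\big|\le\alpha
\]
for every $S\subseteq[n]$ with $|S|\le r$ and every injection $z:S\to[n]$.
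\end{definition}

Given symmetric weights $c(x,y)\ge0$, the \emph{interchange process} exchanges the labels at $x$ and $y$ at rate $c(x,y)$. Its Laplacian and that of a single label are
\[
\Delta_cf(\sigma)=\sum_{x<y}c(x,y)\big(f(\sigma)-f(\sigma\circ(x\,y))\big),\qquad
\Lambda_c\psi(x)=\sum_yc(x,y)\big(\psi(x)-\psi(y)\big).
\]
Throughout, $\lambda$ is the second smallest eigenvalue of $\Lambda_c$.

\subsection{Main Results}

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $r\in\mathbb N$ and $\alpha>0$ such that the following holds for all $n\geq 2$, all weights $c$ and all $t\ge0$. If $f:S_n\to[0,1]$ is $(r,\alpha)$-resilient and $g:S_n\to[0,1]$ is arbitrary, then the stationary interchange process satisfies
\[
\EE[f(\sigma_0)g(\sigma_t)]\le\Gamma_{e^{-\lambda t}}(\mu_f,\mu_g)+\eps .
\]
\end{theorem}

Weighted majorities attain this bound asymptotically on complete graphs, paths, tori and hypercubes; see Proposition~\ref{prop:tight}.

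The theorem follows from two results. The first applies to any random permutation $W$. Put $P_Wg(\sigma)=\EE[g(\sigma W)]$. Let $V_{\ge L}$ be the orthogonal complement of the functions that depend on fewer than $L$ values of $\sigma$.

\begin{theorem}[Spectral criterion]\label{thm:criterion}
For every $\eps>0$ and $0<\rho<1$ there are $L,r\in\mathbb N$ and $\alpha>0$ with the following property. Suppose that $W$ is a random element of $S_n$ and
\begin{equation}\label{eq:spectral}
\|P_Wh\|_2\le\rho^L\|h\|_2\qquad\text{for all }h\in V_{\ge L}.
\end{equation}
Then $\ip{f}{P_Wg}\le\Gamma_\rho(\mu_f,\mu_g)+\eps$ for every $(r,\alpha)$-resilient $f:S_n\to[0,1]$ and every $g:S_n\to[0,1]$.
\end{theorem}

No independence, reversibility or symmetry is assumed of $W$. The second result verifies \eqref{eq:spectral} for the interchange process.

\begin{theorem}\label{thm:levels}
For every $L\in\mathbb N$ and $\delta>0$ there is $n_0$ such that, for all $n\ge n_0$ and all weights $c$, we have $\Delta_c\succeq(1-\delta)L\lambda$ on $V_{\ge L}$.
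\end{theorem}

\subsection{An Example}

Perturb a ranking of $n$ items by swapping each adjacent pair at rate $1$ for time $sn^2/\pi^2$. Then $e^{-\lambda t}\to e^{-s}$. By Theorem~\ref{thm:main}, a sufficiently resilient balanced yes/no rule changes its answer with probability at least $\arccos(e^{-s})/\pi-\eps$. An asymptotically optimal rule marks half of the items $+1$ and the rest $-1$, and takes the majority of the marks with weight $\cos(\pi(x-\frac12)/n)$ at position $x$.

Resilience cannot be replaced by the condition that each transposition has small influence. Let $A$ be the event that $\sigma(x)\neq x$ for all $x\le n\ln2$. Its probability tends to $1/2$, and each transposition changes it with probability $O(1/n)$. Under random transpositions with $e^{-\lambda t}=\rho$, Poisson approximation gives $\PP[\sigma_0,\sigma_t\in A]\to2^{\rho-2}$. At $\rho=1/2$ this exceeds $\Gamma_{1/2}(\frac12,\frac12)=\frac13$.

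\subsection{Motivation}

Aldous' conjecture, proved in \cite{CLR}, says that $\Delta_c$ and $\Lambda_c$ have the same spectral gap. So one particle determines the largest correlation coefficient between real functions of $\sigma_0$ and $\sigma_t$. Theorem~\ref{thm:main} is a nonlinear counterpart, in which one particle gives the sharp bound for resilient \emph{events}. The gain is largest for small $\lambda t$. The gap shows that a balanced event changes with probability at least about $\lambda t/2$, while for resilient events we obtain about $\sqrt{2\lambda t}/\pi$.

\subsection{Proof Ideas}

The proof has three parts.
\begin{itemize}
\item We split the labels into random blocks of bounded size. Permuting within blocks makes $S_n$ a union of product spaces. On each of them we freeze the boundedly many influential blocks. Resilience ensures that this barely changes the mean of $f$.
\item We randomize the other blocks, simultaneously in $\sigma$ and $\sigma W$. A Gaussian functional increases along this flow provided that the cosine of the angle between two gradients is at most $\rho$. The $L$-th tensor power of a gradient lies almost in $V_{\ge L}$, so \eqref{eq:spectral} bounds the $L$-th moment of this cosine.
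\item For Theorem~\ref{thm:levels}, we divide $d$ particles into isolated and clustered ones. Each isolated particle costs energy $\lambda$ by the definition of the gap. Each clustered particle costs $\lambda$ by negative correlation.
\end{itemize}

\subsection{Context and Related Work}

From Mossel \cite{Mossel} we use the method of conditioning on boundedly many influential coordinates, controlling the conditional mean of $f$ by resilience, and averaging out that of $g$. The interpolation is that of Mossel and Neeman \cite{MN}; a discrete form appears in \cite{DMN}. Those proofs obtain the bound on the cosine from the product structure of the noise, which is absent here.

Noise sensitivity on $S_n$ was studied by Wimmer \cite{Wimmer} and by Amir and Ghosh \cite{AG}, and for exclusion processes in \cite{BGS}. The comparison in Lemma~\ref{lem:compare} comes from Alon and Kozma \cite{AK}; see also \cite{HKS}. Alon \cite{Alon} bounds the least eigenvalues on Specht modules in terms of $\lambda$, also using ordered tuples. Lemma~\ref{lem:crude} is a bound of this kind, and we claim no novelty for it. We need the asymptotically exact constant, since any loss would change the exponent in Theorem~\ref{thm:main}. For the Heisenberg model on boxes, the low energy levels are treated in \cite{NSS}. Our division into clusters is modelled on the Hunziker--van Winter--Zhislin theorem \cite{RS}.

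\subsection{Paper structure}

Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:criterion} proves Theorem~\ref{thm:criterion}, and Section~\ref{sec:interchange} proves Theorems~\ref{thm:levels} and~\ref{thm:main}. Section~\ref{sec:apps} establishes tightness and gives two applications. We do not optimize $r$ and $\alpha$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Gaussian Bound}

The function $\Gamma_\rho(a,b)$ is continuous in $(\rho,a,b)\in[0,1]^3$. It increases in $\rho$ from $ab$ to $\min(a,b)$, and it is $1$-Lipschitz in each of $a$ and $b$. For $0<\rho<1$, the function $J=\Gamma_\rho$ is smooth on $(0,1)^2$, and differentiation gives \cite{MN,DMN}
\begin{equation}\label{eq:hessian}
J_{11},J_{22}\le0\le J_{12},\qquad J_{11}J_{22}=\rho^2J_{12}^2 .
\end{equation}

\subsection{Levels}

A partition $\kappa=(n-d,\nu)$ of $n$ has \emph{level} $d$. Let $V_d$ be the sum of the isotypic components of $L^2(S_n)$ of level $d$, and write $f^{=d}$, $f^{<d}$, etc., for orthogonal projections. Left and right translations preserve $V_d$. We use the following standard facts \cite{DS,EFP}.
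\begin{itemize}
\item $V_{\le d}$ is spanned by the indicators of the events $\sigma|_S=z$ with $|S|\le d$. This agrees with the earlier definition of $V_{\ge L}$.
\item Let $M_d$ be the space of functions on injective $d$-tuples from $[n]$. The irreducibles occurring in $M_d$ are those of level at most $d$.
\item For fixed $\nu$, we have $\dim\kappa=(1+o(1))\binom nd\dim\nu$.
\item Let $\Delta_*$ be $\Delta_c$ for $c\equiv1$. It acts on $\kappa$ by $\binom n2$ minus the sum of the contents of $\kappa$. That sum lies between $\binom{n-d}2-\binom{d+1}2$ and $n(n-d-1)/2$, so
\begin{equation}\label{eq:complete}
nd/2\preceq\Delta_*\preceq nd\qquad\text{on }V_d.
\end{equation}
\end{itemize}

For a set $I$ of labels, define
\[
f_I=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}\EE\big[f\bigm|\sigma^{-1}|_{I'}\big],\qquad A_df=\sum_{|I|=d}f_I.
\]

\begin{lemma}\label{lem:Ad}
For fixed $d$, we have $\|A_df-f^{=d}\|_2\le o(1)\|f\|_2$ as $n\to\infty$. If $f$ is $(d,\alpha)$-resilient and $|I|=d\ge1$, then $\|f_I\|_\infty\le2^d\alpha$.
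\end{lemma}

\begin{proof}
The second claim holds because the signs sum to zero. For the first, let $n\ge2d$. Each conditional expectation is an average over a conjugate of $S_{n-j}$, where $j=|I'|$, and $A_d$ is central in the group algebra. Taking traces, $A_d$ acts on $\kappa=(n-e,\nu)$ by the scalar
\[
\frac1{\dim\kappa}\binom nd\sum_{j=0}^d(-1)^{d-j}\binom dj m_j,
\]
where $m_j$ is the dimension of the $S_{n-j}$-invariant vectors. The branching rule gives $m_j=\binom je\dim\nu$. Hence the scalar is zero for $e\ne d$, and it is $1+o(1)$ for $e=d$.
\end{proof}

\subsection{Blocks}

Let $B_1,\dots,B_m$, where $m=\lfloor n/k\rfloor$, be disjoint sets of $k$ labels. The group $H=\prod_b\mathrm{Sym}(B_b)$ acts by $\sigma\mapsto h\sigma$, and each coset $H\sigma$ is a copy of the product space $S_k^m$. Let $E_b$ average over $\mathrm{Sym}(B_b)$, and put
\[
D_b=1-E_b,\qquad\Pi_S=\prod_{b\in S}D_b\prod_{b\notin S}E_b,\qquad\Pi_d=\sum_{|S|=d}\Pi_S,\qquad T_\eta=e^{-\eta\sum_bD_b}.
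\]
These operators commute and preserve levels. On a coset, an event $\sigma|_S=z$ depends on at most $|S|$ blocks. Therefore
\begin{equation}\label{eq:kill}
D_{b_1}\cdots D_{b_L}=0\quad\text{on }V_{<L}\qquad\text{whenever }b_1,\dots,b_L\text{ are distinct}.
\end{equation}
By hypercontractivity \cite[Chapter 10]{OD}, for each $\eta>0$ and $k$ there is $p\in(2,3]$ such that
\begin{equation}\label{eq:hyper}
\|T_\eta h\|_p\le\|h\|_2\qquad\text{for all $m$ and all }h:S_k^m\to\mathbb R .
\end{equation}

\section{Proof of the spectral criterion}\label{sec:criterion}

\subsection{Resilience on the Cosets}

We first transfer resilience from $S_n$ to the cosets of $H$, up to an error in $L^2$.

\begin{lemma}\label{lem:transfer}
For every $\eps>0$ and $d_0$ there are $k$ and $n_0$ with the following property. Let $n\ge n_0$, and let $f:S_n\to[0,1]$ be $(d_0,\alpha)$-resilient with $\|f^{>d_0}\|_2\le\eps$. Then there are blocks of size $k$ and a function $f^\circ$ such that
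\[
\|f-f^\circ\|_2\le3\eps,\qquad\Pi_\emptyset f^\circ=\mu_f,\qquad\|\Pi_Sf^\circ\|_\infty\le(4k)^{d_0}\alpha\quad(S\ne\emptyset).
\]
\end{lemma}

\begin{proof}
Put $f^\circ=\mu_f+\sum_{d=1}^{d_0}\Pi_dA_df$. The function $f_I$ is invariant under every block that misses $I$. So for $|I|=|S|=d$ we have $\Pi_Sf_I=0$, unless $I$ contains one label from each block of $S$. There are $k^d$ such sets, and each has $\|\Pi_Sf_I\|_\infty\le4^d\alpha$ by Lemma~\ref{lem:Ad}. This proves the last two assertions for any choice of blocks.

Now choose the blocks uniformly at random. The average of the projection $1-\Pi_d$ is central. It therefore acts on an irreducible $\kappa$ by the rank of $1-\Pi_d$ on $\kappa$, divided by $\dim\kappa$.

In $M_d$, the range of $\Pi_d$ contains every product $\prod_a\psi_a(x_a)$ in which the $\psi_a$ have sum zero and are supported on distinct blocks. Thus the rank of $1-\Pi_d$ on $M_d$ is at most
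\[
n^d-m(m-1)\cdots(m-d+1)(k-1)^d\le(d/k+o(1))n^d .
\]
A representation of level $d$ embeds in $M_d$ and has dimension at least $(1-o(1))n^d/d!$. Hence
\[
\EE\Big\|\sum_{d=1}^{d_0}(1-\Pi_d)f^{=d}\Big\|_2^2\le\frac{d_0\cdot d_0!}k+o(1).
\]
For $k>d_0\cdot d_0!/\eps^2$ and large $n$, some choice of blocks makes this norm at most $\eps$. The rest of $f-f^\circ$ is $f^{>d_0}+\sum_d\Pi_d(f^{=d}-A_df)$, whose norm is at most $\eps+o(1)$.
\end{proof}

\subsection{Freezing the Influential Blocks}

Fix $0<\eps<1/2$ and $0<\rho<1$. Choose $\rho'\in(\rho,1)$ with $\Gamma_{\rho'}\le\Gamma_\rho+\eps$, and put
\[
J(a,b)=\Gamma_{\rho'}\big(\eps+(1-2\eps)a,\ \eps+(1-2\eps)b\big).
\]
Then $J$ satisfies \eqref{eq:hessian} with $\rho'$, and
\begin{equation}\label{eq:J}
ab-2\eps\le J(a,b)\le\Gamma_\rho(a,b)+3\eps .
\end{equation}
Let $C\ge1$ bound the derivatives of $J$ of order at most three on $[0,1]^2$. Fix an even $L$ with
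\begin{equation}\label{eq:L}
C(\rho/\rho')^L\le\eps .
\end{equation}

If $\cS$ assigns a set of blocks to each coset, let $E^{\cS}$ be the operator that acts on each coset by $\prod_{b\notin\cS}E_b$. It is an orthogonal projection.

\begin{proposition}\label{prop:core}
For every $\eta>0$ and $k$ there is $M$, independent of $n$, with the following property. For all blocks of size $k$, all $W$ satisfying \eqref{eq:spectral} and all $f,g:S_n\to[0,1]$, there is $\cS$ with $|\cS|\le M$ on every coset and
\[
\ip{T_{2\eta}f}{P_WT_{2\eta}g}\le\Gamma_\rho(\mu_f,\mu_g)+7\eps+\|E^{\cS}T_{2\eta}f-\mu_f\|_2 .
\]
\end{proposition}

We set up the proof here and complete it after Lemma~\ref{lem:tensor}. Let $X$ be uniform and independent of $W$, and put $Y=XW$. Left and right multiplication commute, so $(hX,hY)$ has the law of $(X,Y)$ for every $h\in H$. In joint expectations, quantities built from $f$ are evaluated at $X$, and those built from $g$ at $Y$.

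Let $I_b(f)(\sigma)$ be the average of $(D_bT_\eta f)^2$ over $H\sigma$. On every coset,
\[
\sum_bI_b(f)\le\max_j je^{-2\eta j}\le1/\eta .
\]
For a threshold $\tau$, let $\cS_f=\{b:I_b(f)>\tau\}$, and define $\cS_g$ in the same way.

Let $N$ be a large integer. There is a threshold $\tau=4^{-j}$, with $N\le j<2N$, such that
\begin{equation}\label{eq:mismatch}
\EE\sum_{b\in\cS_f\triangle\cS_g}\sqrt{I_b(f)I_b(g)}\le\frac4{\eta N}.
\end{equation}
Indeed, for $0<x<y$ at most $1+\log_4(y/x)$ thresholds lie in $[x,y)$, and $\sqrt{xy}\,(1+\log_4(y/x))\le2y$. So the left side of \eqref{eq:mismatch}, summed over $j$, is at most $4/\eta$. Fix such a $\tau$. Then $|\cS_f|\le M:=4^{2N}/\eta$.

Define, coset by coset,
\[
F_s=\exp\Big(-s\sum_{b\notin\cS_f}D_b\Big)T_{2\eta}f,\qquad u_b=1[b\notin\cS_f]\,D_bF_s ,
\]
and define $G_s$ and $v_b$ from $g$ likewise. The functions $F_s,G_s$ take values in $[0,1]$, and $E_bu_b=E_bv_b=0$. We regard $u=(u_b)$ and $v=(v_b)$ as vectors, depending on $s$. We write $|u|$ for the Euclidean norm and $\|u\|^2=\EE|u|^2$.

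Take $p$ from \eqref{eq:hyper} and put $\omega=4^{-N(p/2-1)}/\eta$. Then
\begin{gather}
\|u\|^2\le e^{-2s}/\eta,\qquad\int_0^\infty\|u\|^2\,ds\le\tfrac12,\label{eq:u1}\\
\sum_b\EE|u_b|^p\le e^{-2s}\omega,\qquad\sum_b\EE|D_bu|^2\le\eta^{-2},\label{eq:u2}
\end{gather}
and the same bounds hold for $v$. To see this, consider a coset with $b\notin\cS_f$. There $u_b=T_\eta h$ for a function $h$ with $\|h\|_2^2\le e^{-2s}I_b(f)$, and $I_b(f)\le4^{-N}$. This gives the first bound in each line. The integral bound follows from $\frac d{ds}\|F_s\|_2^2=-2\|u\|^2$. The last sum is at most $\max_jj^2e^{-4\eta j}$.

\subsection{The Tensor Power Argument}

In this subsection $o_N(1)$ tends to zero as $N\to\infty$ with $\eps,\rho,\eta,k$ fixed, uniformly in all other data.

\begin{lemma}\label{lem:tensor}
For every $s\ge0$,
\[
\EE\big(u\cdot v-\rho'|u||v|\big)_+\le(\rho/\rho')^L\|u\|\|v\|+o_N(1)\|v\| .
\]
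\end{lemma}

\begin{proof}
Let $\Theta(u)=(u/|u|)^{\otimes(L-1)}$, with $\Theta(0)=0$. Put $U=u\otimes\Theta(u)$ and $V=v\otimes\Theta(v)$. Then $|U|=|u|$, $|V|=|v|$ and $U\cdot V=|u||v|\cos^L\theta$, where $\theta$ is the angle between $u$ and $v$. Since $L$ is even,
\[
(u\cdot v-\rho'|u||v|)_+\le(\rho')^{-L}\,U\cdot V .
\]
Each coordinate of $U$ is a function of $X$ alone, and each coordinate of $V$ is a function of $Y$ alone. Applying \eqref{eq:spectral} coordinatewise gives
\[
\EE[U\cdot V]\le\rho^L\|u\|\|v\|+\|U^{<L}\|\|v\| .
\]
It remains to show that $\|U^{<L}\|=o_N(1)$.

The coordinates $U_\beta$, $\beta=(b_1,\dots,b_L)$, that have a repeated index have total squared norm at most $L^2\EE\max_bu_b^2\le L^2\omega^{2/p}$. If the indices are distinct, then $D_{b_1}\cdots D_{b_L}U_\beta\in V_{\ge L}$, by \eqref{eq:kill} and self-adjointness. In that case
\[
\|U_\beta^{<L}\|_2^2\le\|(1-D_{b_1}\cdots D_{b_L})U_\beta\|_2^2\le\sum_i\|E_{b_i}U_\beta\|_2^2 .
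\]
The tensor $U$ is symmetric, so
\[
\|U^{<L}\|^2\le L^2\omega^{2/p}+L\sum_b\big\|E_b[u_b\Theta(u)]\big\|^2 .
\]

As $E_bu_b=0$, we may replace $\Theta(u)$ here by $\Theta(u)-\Theta(E_bu)$. Where $u\neq0$, this difference has length at most $2L\min(1,|D_bu|/|u|)$. It therefore suffices to bound
\[
\Sigma=\sum_b\EE\big[u_b^2\min(1,|D_bu|^2/|u|^2)\big].
\]
Let $\delta>0$. The terms with $|u|\le\delta$ contribute at most $\delta^2$, and those with $|D_bu|\le\delta|u|$ contribute at most $\delta^2/\eta$. In the remaining terms $|D_bu|>\delta^2$. By H\"older's inequality and \eqref{eq:u2}, they contribute at most
\[
\Big(\sum_b\EE|u_b|^p\Big)^{2/p}\Big(\sum_b\PP[|D_bu|>\delta^2]\Big)^{1-2/p}\le\omega^{2/p}(\eta^{-2}\delta^{-4})^{1-2/p}.
\]
Letting $N\to\infty$ and then $\delta\to0$ shows that $\Sigma=o_N(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Let $\varphi(s)=\EE J(F_s,G_s)$, so that $\varphi'(s)=-\sum_b\EE[J_1u_b+J_2v_b]$. The law of $(X,Y)$ is $H$-invariant and $E_bu_b=0$. Hence we may subtract $J_1(E_bF_s,E_bG_s)$ from $J_1$ in the $b$-th term. By Taylor's theorem the difference is
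\[
J_{11}D_bF_s+J_{12}D_bG_s+O(C)\big((D_bF_s)^2+(D_bG_s)^2\big),
\]
with derivatives evaluated at $(F_s,G_s)$. Multiplying by $u_b$ gives
\[
J_{11}u_b^2+J_{12}u_bv_b+O(C)\big(|u_b|^3+|v_b|^3+1[b\in\cS_g]\,|u_b||D_bG_s|\big).
\]
The term $J_2v_b$ is treated symmetrically.

Since $|u_b|,|v_b|\le1$ and $p\le3$, the cubic errors are controlled by \eqref{eq:u2}. For the last error, condition on $HX$ and $W$. Both $X$ and $Y$ are then uniform on their cosets, so Cauchy--Schwarz and \eqref{eq:mismatch} bound its expected sum over $b$ by $4e^{-s}/(\eta N)$. Consequently
\begin{align*}
\varphi'(s)&\ge-\EE\big[J_{11}|u|^2+2J_{12}\,u\cdot v+J_{22}|v|^2\big]-o_N(1)e^{-s}\\
&\ge-2C\,\EE\big(u\cdot v-\rho'|u||v|\big)_+-o_N(1)e^{-s}.
\end{align*}
The second line uses $-J_{11}|u|^2-J_{22}|v|^2\ge2\rho'J_{12}|u||v|$, which follows from \eqref{eq:hessian}.

Integrate over $s$, using Lemma~\ref{lem:tensor}, \eqref{eq:u1} and \eqref{eq:L}. For large $N$ we obtain $\varphi(0)\le\varphi(\infty)+2\eps$.

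The function $J$ is $1$-Lipschitz in its first argument and concave in its second, and $\EE G_\infty=\mu_g$. Thus
\[
\varphi(\infty)\le J(\mu_f,\mu_g)+\|F_\infty-\mu_f\|_2 .
\]
Since $F_\infty=E^{\cS_f}T_{2\eta}f$, the proposition follows from \eqref{eq:J}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Take $L$ as in \eqref{eq:L}; in particular $\rho^L\le\eps$. Put $\eta=\eps/L$ and choose $d_0$ with $e^{-\eta d_0/2}\le\eps$. Take $k,n_0$ from Lemma~\ref{lem:transfer}, and then $M$ from Proposition~\ref{prop:core}. Set
\[
r=\max(d_0,n_0),\qquad\alpha=\eps\,2^{-M}(4k)^{-d_0}.
\]
If $n<n_0$, then $|f-\mu_f|\le\alpha$ everywhere and the claim is immediate. Assume $n\ge n_0$.

Let $\tilde f=e^{-\eta\Delta_*/n}f$. This is an average of translates of $f$, so it is $[0,1]$-valued and $(r,\alpha)$-resilient, with mean $\mu_f$. By \eqref{eq:complete}, $\|\tilde f^{>d_0}\|_2\le\eps$. Apply Lemma~\ref{lem:transfer} to $\tilde f$ to obtain blocks and a function $f^\circ$.

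On $V_{<L}$ we have $\|1-e^{-\eta\Delta_*/n}\|\le\eta L$ by \eqref{eq:complete}, and $\|1-T_{2\eta}\|\le2\eta L$ by \eqref{eq:kill}. Using \eqref{eq:spectral} on $V_{\ge L}$, we get
\[
\big|\ip f{P_Wg}-\ip{T_{2\eta}\tilde f}{P_WT_{2\eta}g}\big|\le5\eta L+2\rho^L\le7\eps .
\]
Apply Proposition~\ref{prop:core} to $\tilde f$ and $g$. On every coset,
\[
|E^{\cS}T_{2\eta}f^\circ-\mu_f|\le\sum_{\emptyset\ne S\subseteq\cS}|\Pi_Sf^\circ|\le\eps .
\]
Since $E^{\cS}T_{2\eta}$ is a contraction, $\|E^{\cS}T_{2\eta}\tilde f-\mu_f\|_2\le4\eps$. Altogether $\ip f{P_Wg}\le\Gamma_\rho(\mu_f,\mu_g)+18\eps$. Rescaling $\eps$ completes the proof.
\end{proof}

\section{The interchange process}\label{sec:interchange}

\subsection{Setup}

Theorem~\ref{thm:levels} is trivial for $\lambda=0$, so in proving it we assume $\lambda>0$. We view $\Delta_c=\sum_{x<y}c(x,y)\nabla_{xy}$, where $\nabla_{xy}=1-(x\,y)$, as an element of the group algebra. The notation applies to any symmetric nonnegative matrix, such as the heat kernel $K_s=e^{-s\Lambda_c}$.

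Give $M_d$ the counting inner product, and extend its elements by zero to $[n]^d$. Call $F\in M_d$ \emph{harmonic} if its sum over any one coordinate vanishes. A copy in $M_d$ of an irreducible of level $d$ consists of harmonic functions, because that irreducible does not occur in $M_{d-1}$. So a lower bound on harmonic functions gives the same bound on $V_d$.

Let $K$ be symmetric and stochastic, and let $K^{(a)}$ denote its action on coordinate $a$ of $[n]^d$. Write $x^{ab}$ for $x$ with entries $a,b$ exchanged. Separating moves to empty sites from swaps gives, for $F\in M_d$,
\begin{equation}\label{eq:form}
\begin{split}
\ip F{\Delta_KF}={}&\sum_a\ip F{(1-K^{(a)})F}-\sum_xF(x)^2\sum_{a\ne b}K(x_a,x_b)\\
&+\frac12\sum_x\sum_{a<b}K(x_a,x_b)\big(F(x)-F(x^{ab})\big)^2 .
\end{split}
\end{equation}
The total jump rate is at most $d$, so $\|\Delta_K\|\le2d$ on $M_d$.

\subsection{Prior Results}

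\begin{theorem}[Octopus inequality, {\cite[Theorem 2.3]{CLR}}]
For a site $z$ and numbers $w_x\ge0$, with all indices different from $z$,
\[
\Big(\sum_xw_x\Big)\sum_xw_x\nabla_{zx}\succeq\sum_{x<y}w_xw_y\nabla_{xy}.
\]
\end{theorem}

\begin{theorem}[{\cite[Section VIII.1]{Liggett}}]\label{thm:liggett}
Start a symmetric exclusion process from a deterministic configuration, and let $\pi(y)$ be the probability that $y$ is occupied at time $t$. Then distinct sites $y_1,\dots,y_q$ are all occupied at time $t$ with probability at most $\prod_i\pi(y_i)$.
\end{theorem}

We include a proof of the next lemma because we need its exact constant.

\begin{lemma}[cf.\ \cite{AK,HKS}]\label{lem:compare}
$\Delta_{K_s}\preceq s\Delta_c$ for all $s\geq 0$.
\end{lemma}

\begin{proof}
For a symmetric stochastic $K$, apply the octopus inequality with $w_x=K(z,x)$, and add $K(z,z)\sum_xw_x\nabla_{zx}$ to both sides. This gives
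\[
\sum_{x\ne z}K(z,x)\nabla_{zx}\succeq\sum_{x<y}K(z,x)K(z,y)\nabla_{xy},
\]
where $x$ or $y$ may now equal $z$. Summing over $z$ yields $2\Delta_K\succeq\Delta_{K^2}$. Hence $\Delta_{K_s}\preceq2^j\Delta_{K_{s/2^j}}$, and the right side tends to $s\Delta_c$ as $j\to\infty$.
\end{proof}

\subsection{Energy at Level $d$}

For high levels a rough bound is enough.

\begin{lemma}\label{lem:crude}
On $V_d$ we have $\Delta_c\succeq d\lambda/5$ if $d\le n/4$, and $\Delta_c\succeq d\lambda/(4\ln(2n))$ for every $d$.
\end{lemma}

\begin{proof}
For $s=(\ln8)/\lambda$, the nontrivial eigenvalues of $K=K_s$ are at most $1/8$. So $\ip F{K^{(a)}F}\le\|F\|^2/8$ for harmonic $F$. Testing $K$ on the indicator of $\{x_1,\dots,x_d\}$ gives $\sum_{a,b}K(x_a,x_b)\le d/8+d^2/n$. If $d\le n/4$, then \eqref{eq:form} gives $\Delta_K\succeq d/2$ on $V_d$.

For $s=\ln(2n)/\lambda$, every entry of $K_s$ is at least $1/(2n)$. Thus $\Delta_{K_s}\succeq\Delta_*/(2n)\succeq d/4$ on $V_d$, by \eqref{eq:complete}. In both cases Lemma~\ref{lem:compare} finishes the proof.
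\end{proof}

For bounded levels we need the exact constant. The negative term in \eqref{eq:form} need not be small, for instance on an expander of bounded degree.

\begin{lemma}\label{lem:sharp}
Fix $d$ and $\gamma>0$. Let $K$ be a symmetric stochastic $n\times n$ matrix with $1-K\succeq\gamma$ on vectors of sum zero. Then every harmonic $F\in M_d$ with $\|F\|=1$ satisfies $\ip F{\Delta_KF}\ge d\gamma-o(1)$ as $n\to\infty$, uniformly in $K$ and $F$.
\end{lemma}

\begin{proof}
Let $R=\sum_{j\ge0}2^{-j}K^j$. This matrix is symmetric with row sums $2$. Entrywise, $K\le2R$ and $KR\le2R$.

Fix a large integer $N$. The intervals $[\delta^2,\delta)$, for $\delta=N^{-2^j}$ and $0\le j<N$, are disjoint. So for one of these values of $\delta$, the tuples with some $R(x_a,x_b)\in[\delta^2,\delta)$ carry $F^2$-mass at most $d^2/N$. Call all other tuples \emph{clean}.

Call two sites $y,z$ \emph{close} if $R(y,z)\ge\delta$. Each site is close to itself, and to at most $2/\delta$ sites in all. Let $I(x)\subseteq[d]$ be the set of particles that are close to no other particle. Put
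\[
F_I(x)=F(x)\,1[x\text{ is clean and }I(x)=I].
\]
Then $\|F-\sum_IF_I\|\le d/\sqrt N$. Below, the constants in $O(\cdot)$ depend only on $d$, and $o(1)$ is taken with $N$ fixed.

\medskip\noindent\emph{Step 1: the pieces decouple.}
Consider the transitions between clean tuples that change $I(x)$. Swapping two close particles preserves $I(x)$, and any other swap has rate at most $2\delta$.

Every remaining transition, or its reverse, moves some particle $a$ from a site $y$ close to some $x_b$ to a site $y'$ with $R(y',x_b)<\delta^2$. For fixed $a,b$, the matrix of these rates has row sums at most $1$. Its column sums are at most
\[
\sum_{y\text{ close to }x_b}K(y',y)\le\delta^{-1}(KR)(y',x_b)\le2\delta .
\]
By Schur's test its norm is at most $\sqrt{2\delta}$. Since $\delta\le1/N$,
\begin{equation}\label{eq:decouple}
\ip F{\Delta_KF}\ge\sum_I\ip{F_I}{\Delta_KF_I}-O(N^{-1/2}).
\end{equation}

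Let $\Delta'$ be the Laplacian of the particles outside $I$ alone, with the coordinates in $I$ treated as parameters. Compare \eqref{eq:form} for $\Delta_K$ and for $\Delta'$. The additional swap terms are nonnegative. On the support of $F_I$ we have $K(x_a,x_b)\le2\delta$ whenever $a\in I$ and $b\ne a$. Hence
\begin{equation}\label{eq:split}
\ip{F_I}{\Delta_KF_I}\ge\sum_{a\in I}\ip{F_I}{(1-K^{(a)})F_I}+\ip{F_I}{\Delta'F_I}-O(1/N).
\end{equation}

\medskip\noindent\emph{Step 2: isolated particles.}
Let $a\in I$ and fix the other coordinates. As a function of $x_a$, the indicator $1[I(x)=I]$ is either identically zero, or equal to one outside a set of at most $2d/\delta$ sites. The sum of $F$ over $x_a$ is zero. By Cauchy--Schwarz on the exceptional set, averaging $F\cdot1[I(x)=I]$ over coordinate $a$ gives a function of squared norm at most $2d/(\delta n)$. The gap of $K$ now implies
\begin{equation}\label{eq:isolated}
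\ip{F_I}{(1-K^{(a)})F_I}\ge\gamma\|F_I\|^2-O(N^{-1/2})-o(1).
\end{equation}

\medskip\noindent\emph{Step 3: clustered particles.}
Suppose $q=d-|I|>0$. Let $\mathcal C$ be the set of injective $q$-tuples in which every particle is close to another. For each value of the coordinates in $I$, the function $F_I$ is supported on $\mathcal C$.

Run the $q$-particle process with rates $K$ from any tuple $x$ for time $t=(\ln n)/(2\gamma)$. The occupation probabilities $\pi(y)=\sum_ae^{-t(1-K)}(x_a,y)$ satisfy
\[
\|\pi\|\le q\,(e^{-\gamma t}+n^{-1/2})=2q/\sqrt n .
\]
By Theorem~\ref{thm:liggett}, the process ends in $\mathcal C$ with probability at most $\sum_{y\in\mathcal C}\prod_i\pi(y_i)$.

For $y\in\mathcal C$, the closeness graph on the particles has a spanning forest of stars, each with at least one leaf. There are at most $q^q$ such forests. Let $A$ be the $0/1$ matrix of the closeness relation on sites, so that $\|A\|\le2/\delta$. Summing over the positions of a star with $j\ge1$ leaves gives at most
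\[
\sum_y\pi(y)\big(A\pi(y)\big)^j\le\|\pi\|\,\|A\pi\|^j\le(2/\delta)^j\|\pi\|^{j+1}.
\]
So the process ends in $\mathcal C$ with probability at most $C'n^{-q/2}$, where $C'$ depends only on $d$ and $N$.

For a unit vector $h$ supported on $\mathcal C$, Jensen's inequality and Schur's test give
\[
e^{-t\ip h{\Delta'h}}\le\ip h{e^{-t\Delta'}h}\le C'n^{-q/2}.
\]
Taking logarithms, we obtain
\begin{equation}\label{eq:clustered}
\ip{F_I}{\Delta'F_I}\ge(q\gamma-o(1))\|F_I\|^2 .
\end{equation}

Together, \eqref{eq:decouple}--\eqref{eq:clustered} give $\ip F{\Delta_KF}\ge d\gamma-O(N^{-1/2})-o(1)$. Let $n\to\infty$ and then $N\to\infty$.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:levels}]
Lemma~\ref{lem:crude} covers the levels $d\ge5L$ when $n$ is large. For $L\le d<5L$, choose $\theta>0$ with $(1-e^{-\theta})/\theta>1-\delta$. Apply Lemma~\ref{lem:sharp} to $K_{\theta/\lambda}$, with $\gamma=1-e^{-\theta}$. By Lemma~\ref{lem:compare}, on $V_d$ and for large $n$,
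\[
\Delta_c\succeq\frac\lambda\theta\big(d\gamma-o(1)\big)\succeq(1-\delta)L\lambda. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an integer $Q\geq 3$ such that changing $\rho$ by at most $2/Q$ changes $\Gamma_\rho$ by at most $\eps/2$. Choose $\delta\in(0,1)$ with $\rho^{1-\delta}\le\rho+1/Q$ on $[0,1]$. For $0<i<Q$, let $L_i,r_i,\alpha_i$ be given by Theorem~\ref{thm:criterion} with parameters $\eps/2$ and $i/Q$. Let $n_0$ be large enough for Theorem~\ref{thm:levels} with $\delta$ and every $L_i$. Put $r=\max(n_0,\max_ir_i)$ and $\alpha=\min(\eps,\min_i\alpha_i)$.

Write $\rho=e^{-\lambda t}$. If $n<n_0$, then $f$ is within $\alpha$ of a constant and the claim holds. If $\rho>1-2/Q$, the trivial bound $\min(\mu_f,\mu_g)$ suffices. Otherwise choose $i<Q$ with $\rho+1/Q\le i/Q\le\rho+2/Q$. The operator $e^{-t\Delta_c}$ has the form $P_W$, and its norm on $V_{\ge L_i}$ is at most $\rho^{(1-\delta)L_i}\le(i/Q)^{L_i}$. Theorem~\ref{thm:criterion} completes the proof.
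\end{proof}

\section{Tightness and Applications}\label{sec:apps}

\begin{proposition}\label{prop:tight}
Consider weighted graphs with $n\to\infty$, and times with $e^{-\lambda t}=\rho\in(0,1)$. Suppose that $\lambda$ has an eigenvector $\psi$ with $\sum_x\psi(x)^2=1$ and $\|\psi\|_\infty\to0$. Then for all $a,b\in(0,1)$ there are Boolean functions $f,g$, which are $(r,o(1))$-resilient for every fixed $r$, such that
\[
\mu_f\to a,\qquad\mu_g\to b,\qquad\EE[f(\sigma_0)g(\sigma_t)]\to\Gamma_\rho(a,b).
\]
\end{proposition}

\begin{proof}
Let $\xi:[n]\to\mathbb R$ be uniformly bounded, with mean $0$ and mean square $1$. Put
\[
Z(\sigma)=\sum_x\psi(x)\xi(\sigma(x)),\qquad f=1[Z\le\Phi^{-1}(a)],\qquad g=1[Z\le\Phi^{-1}(b)].
\]
The combinatorial central limit theorem \cite{Hoeffding} shows that $\sum_xw(x)\xi(\sigma(x))$ converges to $N(0,s^2)$ whenever $\sum w=0$, $\sum w^2\to s^2$ and $\|w\|_\infty\to0$. This gives the means. After $r$ values of $\sigma$ are fixed, $Z$ is again a statistic of this form up to $o(1)$, which gives resilience.

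Write $\sigma_s=\sigma_0W_s$ and $m_s=\sum_x\psi(W_sx)\psi(x)$. Then $e^{\lambda s}m_s$ is a martingale. A swap of $x$ and $y$ changes $m_s$ by at most $2\|\psi\|_\infty|\psi(x)-\psi(y)|$. Hence $\EE m_t=\rho$ and
\[
\operatorname{Var}(m_t)\le\int_0^te^{-2\lambda(t-s)}\,4\lambda\|\psi\|_\infty^2\,ds\le2\|\psi\|_\infty^2 .
\]
Condition on $W_t$ and apply the central limit theorem to linear combinations of $\psi$ and $\psi\circ W_t^{-1}$. It follows that $(Z(\sigma_0),Z(\sigma_t))$ converges to a standard Gaussian pair with correlation $\rho$.
\end{proof}

Our first application covers the exclusion process on any graph, at any density and with any number of particle types.

\begin{corollary}
Theorem~\ref{thm:main} holds, with the same $r$ and $\alpha$, for functions on the colourings of $[n]$ with prescribed colour class sizes. Here the dynamics exchanges the colours at $x$ and $y$ at rate $c(x,y)$, and resilience refers to fixing the colours of at most $r$ sites.
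\end{corollary}

\begin{proof}
Fix a colouring $\chi$ of the labels with the prescribed sizes. Given $\sigma|_S$, the colouring $\chi\circ\sigma$ is uniform subject to its values on $S$. So $\sigma\mapsto f(\chi\circ\sigma)$ is resilient, and the theorem applies.
\end{proof}

The second application treats noise with an arbitrary cycle structure.

\begin{corollary}
For every $\eps>0$ and $0\le\rho<1$ there are $r,\alpha$ with the following property. Let $W'$ be conjugation invariant and always have at most $\rho n$ fixed points. Obtain $W$ from $W'$ by multiplying, with probability $1/2$, by an independent uniform transposition. Then $\ip f{P_Wg}\le\Gamma_\rho(\mu_f,\mu_g)+\eps$ for all $f,g:S_n\to[0,1]$ such that $f$ is $(r,\alpha)$-resilient.
\end{corollary}

\begin{proof}
Choose $\rho_1\in(\rho,1)$ with $\Gamma_{\rho_1}\le\Gamma_\rho+\eps/2$, and take $L$ from Theorem~\ref{thm:criterion} for $\eps/2$ and $\rho_1$. By increasing $r$ we may assume that $n$ is large. Let $\bar\chi_\kappa$ be the normalized character. The operator $P_W$ acts on $\kappa$ by the scalar
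\[
\EE[\bar\chi_\kappa(W')]\cdot\tfrac12\big(1+\bar\chi_\kappa((1\,2))\big).
\]

Roichman \cite{Roichman} proved that $|\bar\chi_\kappa(w)|\le\max(\kappa_1/n,\kappa_1'/n,q)^{b|\mathrm{supp}(w)|}$ for absolute constants $b>0$ and $q<1$, where $\kappa'$ is the conjugate partition. So for a large constant $d_0$, the scalar is at most $\rho_1^L$ in absolute value when $\kappa_1,\kappa_1'\le n-d_0$.

If $\kappa_1'>n-d_0$, the second factor is $O(d_0/n)$, by \eqref{eq:complete} applied to $\kappa'$. If $\kappa$ has level $d\in[L,d_0)$, its character polynomial gives $\bar\chi_\kappa(w)=(\mathrm{fix}(w)/n)^d+O_d(1/n)$ \cite[Section I.7]{Macdonald}. Thus \eqref{eq:spectral} holds with $\rho_1$.
\end{proof}

\end{document}
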